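\documentclass{amsart}
\allowdisplaybreaks[4]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ah}{\mathbf{a}_{\rm hom}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

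\title[Strong convergence of charge correlations]{Strong convergence to the homogenized limit of charge correlations for two dimensional massless fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the massless field on $\Z^2$ whose action is a uniformly convex function of the gradient. Homogenization shows that the field is Gaussian on large scales, but with errors which can be far larger than the charge correlation $\langle e^{i\rho[\phi(x)-\phi(0)]}\rangle$ itself. Here the exact asymptotics of such correlations are obtained, for any number of complex charges and any ellipticity ratio. They are given by the Coulomb gas formula times a product of one point amplitudes, with an algebraic rate of convergence. The amplitude is an entire function of the charge. For the dipole gas with positive activity it is positive at every real charge, which answers a question of Spencer in that case.
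\end{abstract}

\maketitle

\section{Introduction.}
In this paper we study the correlation functions of the massless Euclidean fields which serve as random environments in the work of Conlon and Spencer \cite{cs1} and of Conlon and Fahim \cite{cf} on homogenization. Let $V:\R^d\ra\R$ be a $C^2$ function such that
\be \label{A1}
\la I_d\le V''(\xi)\le \La I_d, \qquad \xi\in\R^d,
\ee
for some positive constants $\la,\La$. Let $Q$ be the periodic cube of side $L$ in $\Z^d$, and set $\na_j\phi(x)=\phi(x+e_j)-\phi(x)$. On the space $\Om_Q$ of fields $\phi:Q\ra\R$ modulo constants we have the probability measure
\be \label{B1}
dP_Q \ = \ e^{-H(\phi)}\,d\phi/{\rm normalization}, \qquad H(\phi)=\sum_{x\in Q}V(\na\phi(x)).
\ee
By a {\it massless field} $(\Om,\F,P)$ we mean a weak limit of the laws of $\na\phi$ along a sequence $L\ra\infty$. Expectation is denoted by $\langle\cdot\rangle$. Limits exist by the Brascamp-Lieb inequality \cite{bl}. For even nearest neighbor potentials the limit is unique \cite{fs}, but we shall not use this. No symmetry of $V$ is assumed, so fields with a tilt $p$ are included on replacing $V(\cdot)$ by $V(p+\cdot)$.

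By the Helffer-Sj\"ostrand formula \cite{hs}, the covariance of a massless field is the averaged Green's function of an elliptic operator with coefficients $V''(\na\phi(x))$. Naddaf and Spencer \cite{ns} homogenized this operator and deduced that the field is Gaussian on large scales. Armstrong and Wu \cite{aw} obtained an algebraic rate of homogenization for even nearest neighbor potentials with H\"older continuous second derivative. Pointwise rates for averaged Green's functions were proved in \cite{cs1,cd2} for equations whose coefficients are functions of $\na\phi(x)$. In \cite{cf} they were extended, for $d\ge3$, to functions of $\phi(x)$, which have long range correlations.

We are concerned with the dimension $d=2$ left out of \cite{cf}. Here only differences of the field are defined, and the natural functions of $\phi(x)$ are the exponentials $e^{\mu\phi(x)}$, taken in products whose exponents sum to zero. The basic example is the potential
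\be \label{C1}
V(\xi) \ = \ \tfrac12|\xi|^2-z(\cos\xi_1+\cos\xi_2), \qquad |z|<1.
\ee
For $z\ge0$ this is the sine-Gordon representation of the lattice dipole gas \cite{frs}, and $\langle e^{i\rho[\phi(x)-\phi(0)]}\rangle$ is the correlation of two test charges $\pm\rho$ placed in the gas. Spencer asked for a proof that it has the Gaussian power law decay. The question is recorded in \cite[\S1]{wu} for $\rho=\pi$ and $|z|<1$.

For small $z$ the correlations of the dipole gas have been studied by the renormalization group, see Dimock and Hurd \cite{dh}. Conlon and Dabkowski \cite{cd1} compared its charge correlations with Gaussian ones by means of a stochastic dynamics. For general $V$, Conlon and Spencer \cite{cs2} proved for real $\mu$ the bound
\be \label{D1}
\Big|\log\langle e^{\mu[\phi(x)-\phi(0)]}\rangle-\tfrac12\mu^2\,{\rm Var}[\phi(x)-\phi(0)]\Big| \ \le \ C|\mu|^3,
\ee
uniformly in $x$, provided $V'''$ is bounded and $\La<2\la$. Wu \cite{wu} combined \cite{aw} with the multiscale methods of \cite{mi,bw} to treat small charges at any ratio $\La/\la$, and deduced a local central limit theorem. The difficulty with a large charge $\rho$ is that the expected size of the correlation is $|x|^{-c\rho^2}$, while the function being averaged has modulus one. The error in a central limit theorem is then much larger than the quantity to be computed.

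Our main result needs no assumption beyond (\ref{A1}), and it holds for charges of any size.

\begin{theorem}
Let $d=2$, let $V$ satisfy (\ref{A1}), and let $(\Om,\F,P)$ be a massless field. There exist a symmetric matrix $\ah$ with $\la I_2\le\ah\le\La I_2$, an entire function $Z(\cdot)$ with $Z(0)=1$, and $\al>0$ depending only on $\La/\la$, with the following property. Set
\be \label{E1}
|x|_*=(x\cdot\ah^{-1}x)^{1/2}, \qquad g=\frac{1}{2\pi\sqrt{\det\ah}} \ .
\ee
Let $n\ge2$, let $x_1,\dots,x_n\in\Z^2$ be distinct, and let $\mu_1,\dots,\mu_n\in\C$ satisfy $\sum\mu_j=0$ and $\sum|\mu_j|\le M$. Then
\be \label{F1}
\bigg|\prod_{j<k}|x_j-x_k|_*^{\,g\mu_j\mu_k}\,\Big\langle \exp\sum_{j=1}^n\mu_j\phi(x_j)\Big\rangle-\prod_{j=1}^nZ(\mu_j)\bigg| \ \le \ \frac{C}{\min_{j<k}|x_j-x_k|^{\al}} \ ,
\ee
where $C$ depends only on $\la,\La,n,M$.
\end{theorem}

The distances $|x_j-x_k|$ need not be comparable. Since $Z(\cdot)$ is entire, (\ref{F1}) identifies the leading term for all charges outside a discrete set. In two cases we show that there are no exceptions.

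\begin{theorem}
The function $Z(\mu)$ is positive for all real $\mu$. If $V$ is given by (\ref{C1}) with $0\le z<1$, then $Z(i\rho)>0$ for all real $\rho$, and there is a constant $A(\rho)>0$ such that
\be \label{G1}
\langle e^{i\rho[\phi(x)-\phi(0)]}\rangle \ = \ |x|^{-g\rho^2}\big[A(\rho)+O(|x|^{-\al})\big] \qquad {\rm as \ }|x|\ra\infty.
\ee
\end{theorem}

This answers Spencer's question for $0\le z<1$ and every charge. For $-1<z<0$, where the measure no longer represents a gas with positive weights, Theorem 1.1 still gives (\ref{G1}), with $A(\rho)>0$ outside a discrete set. We have not shown that $\pi$ lies outside that set.

Taking $n=2$ in (\ref{F1}) and applying Cauchy's formula to the logarithm near $\mu=0$, we obtain
\be \label{H1}
{\rm Var}[\phi(x)-\phi(0)] \ = \ 2g\log|x|_*+c_2+O(|x|^{-\al}).
\ee
This is a pointwise Green's function estimate of the kind proved in \cite{cs1,cf}. In the same way, the cumulant of $\phi(x)-\phi(0)$ of any order $k\ge3$ equals $c_k+O(|x|^{-\al})$. Together with Theorem 1.2 this gives (\ref{D1}) on bounded intervals of $\mu$, for any $\La/\la$ and with no condition on $V'''$.

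The proof integrates out the field around a charge one annulus at a time, in such a way that each step makes a small {\it relative} error. In $\S2$ we show that conditional expectation across an annulus is hypercontractive. In $\S3$ and $\S4$ we prove a rate of convergence in homogenization, in the form of an approximate Gaussian integration by parts formula for circle averages. In $\S5$ we deduce that the normalized transfer operator with a charge is close in operator norm to the one without, and prove Theorem 1.1. Theorem 1.2 is proved in $\S6$.

Several ideas are borrowed. The combination of hypercontractivity with the Markov property goes back to Nelson \cite{ne} and Guerra, Rosen and Simon \cite{grs}. Lemma 2.1 is a dual form of an entropy inequality of Ascolani, Lavenant and Zanella \cite{alz}, and we use their transport argument. The iteration in $\S3$ is modeled on that of Armstrong and Smart \cite{as}. The averaging of conditional expectations in Lemma 3.1 comes from Varadhan's nongradient method \cite{va}; it was used for quantitative homogenization of particle systems in \cite{ggm,fgw}.

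\section{Hypercontractive Estimate across an Annulus}
From now on $d=2$. We rescale $\phi$ so that $\la=1$; since $\sum\mu_j=0$, the resulting change in $|\cdot|_*$ is absorbed by a factor $e^{c\mu^2}$ in $Z(\mu)$. Constants $C,c$ depend only on $\La$ unless otherwise stated, and never on $L$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, $\|\cdot\|=\|\cdot\|_2$, and $\|\cdot\|_{\ell^2}$ for the norm of a function on the lattice. Up to the end of Lemma 4.1 the measure is $P_Q$.

The Hessian of $H$ in the direction $h$ lies between $\|\na h\|_{\ell^2}^2$ and $\La\|\na h\|_{\ell^2}^2$. The Brascamp-Lieb inequality \cite{bl} therefore gives
\be \label{A2}
{\rm Var}[F]\le b^2 \quad {\rm if \ } |F'(\phi)h|\le b\|\na h\|_{\ell^2} \ {\rm for \ all \ }\phi,h.
\ee
This remains true if we condition on some values of the field, or add a linear function to $H$. Since $\langle\na\phi(x)\rangle=0$, it follows that for $\R^2$ valued $h$,
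\be \label{B2}
\Big\langle\exp\sum_xh(x)\cdot\na\phi(x)\Big\rangle \ \le \ \exp\big[\|h\|_{\ell^2}^2/2\big].
\ee

For a set $S$ of sites let $\F(S)$ be the $\sigma$ algebra generated by $\phi(x)-\phi(y)$, $x,y\in S$. Conditional expectation given $\F(S^c)$ is obtained by integrating the variables $\phi(x)$, $x\in S$, against $e^{-H}$. Now $H$ couples only sites with $|x-y|_\infty\le1$. Hence if $S'$ contains all sites within this distance of $S$, we have the Markov property
\be \label{C2}
f {\rm \ is \ }\F(S'){\rm \ measurable} \ \Longrightarrow \ \langle f\,|\,\F(S^c)\rangle {\rm \ is \ }\F(S'\setminus S){\rm \ measurable}.
\ee
Let $B_r=\{x:|x|_\infty\le r\}$.

\begin{proposition}
There exists $\ga<1$ depending only on $\La$ with the following property. Let $r,m\ge1$ be integers with $2^mr\le L/4$. If $f$ is $\F(B_r)$ measurable and $f'$ is $\F(\{|x|_\infty\ge2^mr\})$ measurable, then with $s=1+\ga^m$,
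\be \label{D2}
\langle|ff'|\rangle\le\|f\|_s\|f'\|_s, \qquad |\langle ff'\rangle-\langle f\rangle\langle f'\rangle|\le(s-1)\|f\|\,\|f'\|.
\ee
\end{proposition}

We first prove a finite dimensional inequality.

\begin{lem}
Let $\pi=e^{-U}$ be a probability density on $\R^{n_1}\times\R^{n_2}$, where $U$ is $C^2$ and $tI\le U''\le I$ for some $0<t<1$. Then for nonnegative functions $f_1(x_1)$, $f_2(x_2)$ one has $\langle f_1f_2\rangle\le\|f_1\|_p\|f_2\|_p$ with respect to $\pi$, where $p=2-t$.
\end{lem}
\begin{proof}
We may assume each $f_k$ is smooth, positive, and constant outside a compact set. Let $\nu=f_1f_2\pi/\langle f_1f_2\rangle$, and let $T$ be the Knothe-Rosenblatt map from $\nu$ to $\pi$. Thus $T$ is $C^1$, its $i$th component depends only on the first $i$ coordinates and is an increasing bijection in the $i$th, and $\nu(x)=\pi(Tx)\det T'(x)$.

For $k=1,2$ let $S_k$ be the map which replaces the block $x_k$ by the corresponding block of $(1-t)x+tTx$, leaving the other block unchanged. It is a triangular diffeomorphism. Applying $1-t+ty\ge y^t$ to the diagonal entries, we have $\det S_1'\det S_2'\ge(\det T')^t$. The bounds on $U''$ give
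\[
U(S_1x)+U(S_2x)-2U(x)\le tU'(x)(Tx-x)+\tfrac{t^2}{2}|Tx-x|^2\le t[U(Tx)-U(x)].
\]
Hence the functions $\Theta_k(x)=\pi(S_kx)\det S_k'(x)/\nu(x)$ satisfy
\[
\Theta_1\Theta_2 \ \ge \ (\pi/\nu)^{2-t} \ = \ \langle f_1f_2\rangle^p/(f_1f_2)^p.
\]
Since $S_1$ preserves $x_2$, a change of variable shows that $\int f_2^p\Theta_1\nu=\langle f_2^p\rangle$. Similarly $\int f_1^p\Theta_2\nu=\langle f_1^p\rangle$. The Schwarz inequality now yields $\langle f_1^p\rangle\langle f_2^p\rangle\ge\langle f_1f_2\rangle^p$.
\end{proof}

\begin{proof}[Proof of Proposition 2.1]
Suppose first that $m=1$, and give $\Om_Q$ the Euclidean norm $\|\na h\|_{\ell^2}$. Let $U_1$ be the subspace of fields constant on $B_r$, and $U_2'$ the subspace of fields constant on $\{|x|_\infty\ge2r\}$. Let $U_2$ be the orthogonal complement of $U_1\cap U_2'$ in $U_2'$. Take a cutoff $\theta$ equal to $1$ on $B_r$ and to $0$ on $\{|x|_\infty\ge2r\}$, with $|\na_j\theta|\le1/r$.

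If $\bar h$ is the average of $h$ on $B_{2r}$, then $\theta(h-\bar h)\in U_2'$ and $h-\theta(h-\bar h)\in U_1$. By the discrete Poincar\'e inequality the norm of $\theta(h-\bar h)$ is at most an absolute constant times that of $h$. Hence $\Om_Q=U_1\oplus U_2$, and both projections are bounded by an absolute constant. In coordinates given by orthonormal bases of $U_1$ and $U_2$, the Hessian of $H$ lies between $cI$ and $2\La I$. The function $f$ depends only on the $U_2$ coordinates and $f'$ only on the $U_1$ coordinates. Lemma 2.1 gives $\langle|ff'|\rangle\le\|f\|_p\|f'\|_p$ for some $p\in(1,2)$ depending only on $\La$.

Now let $\Pi^{(k)}$ be conditional expectation given $\F(\{|x|_\infty\ge2^kr\})$. By (\ref{C2}) it takes $\F(B_{2^{k-1}r})$ measurable functions to $\F(B_{2^kr})$ measurable functions. On these it is a contraction from $L^p$ to $L^{p/(p-1)}$, by what we have just shown, and also on $L^1$ and on $L^\infty$. By the Riesz-Thorin theorem it is a contraction from $L^{1+y}$ to $L^{1+y/(p-1)}$ for every $y>0$. With $\ga=\sqrt{p-1}$, the operator $\Pi^{(m)}=\Pi^{(m)}\cdots\Pi^{(1)}$ is therefore a contraction from $L^{1+\ga^m}$ to its dual $L^{1+\ga^{-m}}$. This is the first inequality of (\ref{D2}).

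For the second it suffices to consider bounded real $f,f'$ with mean $0$ and norm $1$. We apply the first inequality to $1+\ve f$ and $1\pm\ve f'$, and compare the terms of order $\ve^2$.
\end{proof}

\section{Rate of Convergence for a Variational Problem on $\Om_Q$}
For a function $f$ on $\Om_Q$ we set
\[
\tau_xf(\phi)=f(\phi(x+\cdot)), \qquad \pa_jf=\tau_{e_j}f-f, \qquad D_yf=\pa f/\pa\phi(y).
\]
We write $\pa f=(\pa_1f,\pa_2f)$ and $Df=(D_yf)_{y\in Q}$. Note that $\langle D\tau_xf\cdot D\tau_xf'\rangle=\langle Df\cdot Df'\rangle$. Let $\cH$ be the Sobolev space of real $f$ with $f,Df\in L^2$, in which $C_0^\infty(\Om_Q)$ is dense. With $\ba=V''(\na\phi(0))$ we define
\[
[f]^2=\|\pa f\|^2+\|Df\|^2, \qquad \cE(f,f')=\langle\pa f\cdot\ba\,\pa f'+Df\cdot Df'\rangle,
\]
so that $[f]^2\le\cE(f,f)\le\La[f]^2$. For $e\in\R^2$ consider the variational problem
\be \label{A3}
e\cdot\ba_Qe \ = \ \min_{f\in\cH}J(f), \qquad J(f)=\langle(e+\pa f)\cdot\ba(e+\pa f)+|Df|^2\rangle.
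\ee
A minimizer $\chi_\infty$ exists, since $P_Q$ satisfies a Poincar\'e inequality with a constant depending on $L$. The symmetric matrix $\ba_Q$ lies between $I_2$ and $\La I_2$, and the Euler-Lagrange equation gives $\ba_Qe=\langle\ba(e+\pa\chi_\infty)\rangle$. Let $A_\ell=\ell^{-2}\sum_{x\in[0,\ell)^2}\tau_x$.

\begin{proposition}
There exist $\kappa>0$ and an integer $K\ge4$, depending only on $\La$, with the following property. Let $|e|=1$, and let $\ell\le L/8K$ be a power of $K$. Then there exists $\chi\in\cH$ with $[\chi]\le C$ and $\|\chi\|\le C\ell$ such that the centered flux $q=\ba(e+\pa\chi)-\langle\ba(e+\pa\chi)\rangle$ satisfies
\be \label{B3}
|\langle\ba(e+\pa\chi)\rangle-\ba_Qe|+\|A_\ell q\|+\|DA_\ell\chi\| \ \le \ C\ell^{-\kappa},
\ee
\be \label{C3}
|\langle q\cdot\pa f+D\chi\cdot Df\rangle| \ \le \ C\ell^{-\kappa}[f], \qquad f\in\cH.
\ee
\end{proposition}

The proof uses a cutoff for the dependence of a function on distant variables. Let $\Pi_s$ be conditional expectation given $\F(B_s)$.

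\begin{lem}
Let $1\le\ell\le L/32$ and $f\in\cH$, and set $\tilde f=\ell^{-1}\sum_{s=3\ell}^{4\ell-1}\Pi_sf$. Then $\|\tilde f\|\le\|f\|$ and $[\tilde f]\le C([f]+\ell^{-1}\|f\|)$.
\end{lem}
\begin{proof}
The first bound is clear, and for the second we may assume $f\in C_0^\infty$. If $y\notin B_s$ then $D_y\Pi_sf=0$. If $y\in B_s$ then
\be \label{D3}
D_y\Pi_sf \ = \ \Pi_sD_yf-{\rm Cov}_s(f,D_yH),
\ee
where ${\rm Cov}_s$ is the covariance conditional on $\F(B_s)$. Since $D_yH$ is $\F(y+B_1)$ measurable, the covariance vanishes unless $|y|_\infty=s$. In that case we may replace $f$ in it by $\Pi_{s+1}f$.

For any $h:Q\ra\R$ we have $\sum_yh(y)D_yH=\sum_x\na h(x)\cdot V'(\na\phi(x))$. By (\ref{A2}) this has conditional variance at most $8\La^2\|h\|_{\ell^2}^2$. By duality,
\[
\sum_{|y|_\infty=s}\|{\rm Cov}_s(f,D_yH)\|^2 \ \le \ 8\La^2\|(\Pi_{s+1}-\Pi_s)f\|^2.
\]
The right side sums over $s$ to at most $8\La^2\|f\|^2$. Each $y$ occurs for only one $s$, so $\|D\tilde f\|\le\|Df\|+C\ell^{-1}\|f\|$.

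Next let $\Pi_s'$ be conditional expectation given $\F(B_s+e_j)$. Then
\[
\pa_j\Pi_sf \ = \ \Pi_s'\pa_jf+(\Pi_s'-\Pi_s)f.
\]
Since $B_{s-1}\subset B_s+e_j\subset B_{s+1}$, the last term lies in the range of the projection $\Pi_{s+1}-\Pi_{s-1}$, and its norm is at most $2\|(\Pi_{s+1}-\Pi_{s-1})f\|$. These ranges are orthogonal for distinct $s$ of the same parity. Hence $\|\pa_j\tilde f\|\le\|\pa_jf\|+4\ell^{-1}\|f\|$.
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
Let $\ell_n=K^n$, where $K\ge4$ is chosen below, and let $\cH_n$ be the space of $\F(B_{\ell_n})$ measurable functions in $\cH$. Let $\chi_n$ be the minimizer in
\[
E_n \ = \ \min_{f\in\cH_n}\big\{J(f)+\ell_n^{-2}\|f\|^2\big\},
\]
and $q_n$ the corresponding centered flux. The sequence $E_n$ decreases and $E_0\le\La$, whence $[\chi_n]\le C$ and $\|\chi_n\|\le C\ell_n$. In what follows we assume $\ell_n\le L/8K$. We set
\[
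\Delta_n=E_n-e\cdot\ba_Qe, \qquad t_n=E_n-E_{n+1}, \qquad \om_n=\|A_{\ell_n}q_n\|+\|DA_{\ell_n}\chi_n\|.
\]
Expanding the quadratic functionals about their minimizers, we have
\be \label{E3}
\Delta_n \ = \ \cE(\chi_n-\chi_\infty,\chi_n-\chi_\infty)+\ell_n^{-2}\|\chi_n\|^2,
\ee
\[
t_n=\cE(\chi_n-\chi_{n+1},\chi_n-\chi_{n+1})+\ell_{n+1}^{-2}\|\chi_n-\chi_{n+1}\|^2+(\ell_n^{-2}-\ell_{n+1}^{-2})\|\chi_n\|^2.
\]
In particular,
\be \label{F3}
[\chi_n-\chi_{n+1}]+\ell_n^{-1}\|\chi_n\|+\ell_{n+1}^{-1}\|\chi_{n+1}\| \ \le \ C\sqrt{t_n} \ .
\ee

We first show that if $K$ is large then
\be \label{G3}
\om_{n+1} \ \le \ \om_n/2+C\sqrt{t_n} \ .
\ee
By (\ref{F3}) we may replace $q_{n+1},\chi_{n+1}$ by $q_n,\chi_n$ in the definition of $\om_{n+1}$, at a cost $C\sqrt{t_n}$. Observe that $A_{\ell_{n+1}}=K^{-2}\sum_{y\in[0,K)^2}\tau_{\ell_ny}A_{\ell_n}$. The function $A_{\ell_n}q_n$ has mean zero and is $\F(B_{2\ell_n})$ measurable. By (\ref{D2}), its correlation coefficient with its translate by $\ell_ny$ is at most $C(1+|y|)^{-c}$. The gradient $DA_{\ell_n}\chi_n$ is supported in $B_{2\ell_n}$, so it is orthogonal to $D\tau_{\ell_ny}A_{\ell_n}\chi_n$ when $|y|_\infty>4$. Averaging over $y$ therefore reduces both norms by a factor $2$, once $K$ is sufficiently large depending on $\La$. This proves (\ref{G3}).

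Next we estimate the residual
\[
\cR_n(f) \ = \ \langle q_n\cdot\pa f+D\chi_n\cdot Df\rangle \ = \ \cE(\chi_n-\chi_\infty,f).
\]
We claim that
\be \label{H3}
|\cR_n(f)| \ \le \ C(\om_n+\sqrt{t_n})[f], \qquad f\in\cH.
\ee
Write $f=A_{\ell_n}^*f+h$. Moving the average onto $q_n$ and $\chi_n$, we see that $|\cR_n(A^*_{\ell_n}f)|\le\om_n[f]$. The remainder satisfies $[h]\le2[f]$ and $\|h\|\le2\ell_n[f]$. Lemma 3.1 with $\ell=\ell_n$ then gives $\tilde h\in\cH_{n+1}$ with $[\tilde h]+\ell_n^{-1}\|\tilde h\|\le C[f]$.

For $s\ge3\ell_n$ we have $\cR_n(\Pi_sh)=\cR_n(h)$. Indeed $\pa^*q_n$ and $D\chi_n$ are $\F(B_s)$ measurable. Moreover $D_y\chi_n=0$ unless $y\in B_{\ell_n}$, and for these $y$ the operators $D_y$ and $\Pi_s$ commute by (\ref{D3}). The Euler-Lagrange equation for $\chi_{n+1}$ now yields
\[
\cR_n(h) \ = \ \cR_n(\tilde h) \ = \ \cE(\chi_n-\chi_{n+1},\tilde h)-\ell_{n+1}^{-2}\langle\chi_{n+1}\tilde h\rangle.
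\]
By (\ref{F3}) this is at most $C\sqrt{t_n}\,[f]$ in absolute value, which proves (\ref{H3}).

Taking $f=\chi_n-\chi_\infty$ in (\ref{H3}) and using (\ref{E3}), (\ref{F3}), we get $\Delta_n\le C(\om_n^2+t_n)$. From (\ref{G3}) we have $\om_{n+1}^2\le\om_n^2/2+C_1t_n$. Hence $b_n=\om_n^2+(C_1+1)\Delta_n$ satisfies
\[
b_n-b_{n+1} \ \ge \ \om_n^2/2+t_n \ \ge \ cb_n.
\]
Since $b_0\le C$, it follows that $b_n\le C\ell_n^{-2\kappa}$ for some $\kappa>0$. By (\ref{E3}) we then have $[\chi_n-\chi_\infty]\le C\ell_n^{-\kappa}$, and so $\chi=\chi_n$ satisfies (\ref{B3}), (\ref{C3}).
\end{proof}

\section{Approximate Gaussian Integration by Parts}
The adjoint of $D_x$ is $D_x^*=-D_x+D_xH$. It maps $\cH$ into $L^2$, since $\|D_x^*f\|^2=\|D_xf\|^2+\langle f^2D_x^2H\rangle$. For $w:Q\ra\cH$ we write $D^*w=\sum_xD_x^*w(x)$, so that
\be \label{A4}
\langle F\,D^*w\rangle \ = \ \sum_x\langle w(x)D_xF\rangle, \qquad F\in\cH.
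\ee

\begin{lem}
Let $\ell$ be as in Proposition 3.1, and let $\chi^1,\chi^2$ be the functions it provides for $e=e_1,e_2$. For $u:Q\ra\R$ set $w(x)=u(x)+\sum_j\na_ju(x)\,\tau_x\chi^j$. Then
\be \label{B4}
\Big\|D^*w-\sum_x\na u(x)\cdot\ba_Q\na\phi(x)\Big\| \ \le \ C\ell^{-\kappa}\|\na u\|_{\ell^2}+C\ell\|\na\na u\|_{\ell^2}.
\ee
\end{lem}
\begin{proof}
The function to be estimated has mean zero. The operator $D^*D$ is essentially self-adjoint on $C_0^\infty(\Om_Q)$, being equivalent to a Schr\"odinger operator whose potential is continuous and bounded below. Its kernel consists of the constants. It is therefore enough to test against functions $F=D^*\zeta$ with $\zeta=D\Psi$, $\Psi\in C_0^\infty$, and $\|F\|=1$.

Commuting $D_x$ with $D_y^*$ in (\ref{A4}) gives the Helffer-Sj\"ostrand identity
\be \label{C4}
\langle F\,D^*w\rangle \ = \ \sum_x\big\langle\na w(x)\cdot(\tau_x\ba)\na\zeta(x)+Dw(x)\cdot D\zeta(x)\big\rangle,
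\ee
valid for any $w:Q\ra\cH$. Set $\cN_\zeta(x)^2=\|\na\zeta(x)\|^2+\|D\zeta(x)\|^2$. Taking $\zeta$ in place of $w$ we see that $\|\cN_\zeta\|_{\ell^2}\le1$. From (\ref{A4}) we also have
\[
\Big\langle F\sum_x\na u(x)\cdot\ba_Q\na\phi(x)\Big\rangle \ = \ \sum_x\langle\na u(x)\cdot\ba_Q\na\zeta(x)\rangle.
\]
By the discrete Leibniz rule and Proposition 3.1,
\[
\Big\|(\tau_x\ba)\na w(x)-\ba_Q\na u(x)-\sum_j\na_ju(x)\,\tau_xq^j\Big\|\le C\ell^{-\kappa}|\na u(x)|+C\ell|\na\na u(x)|.
\]
We drop the index $j$ and put $b=\na_ju$. It remains to bound
\[
\Sigma(b,\zeta) \ = \ \sum_xb(x)\big\langle\tau_xq\cdot\na\zeta(x)+D\tau_x\chi\cdot D\zeta(x)\big\rangle
\]
by $C\ell^{-\kappa}\|b\|_{\ell^2}+C\ell\|\na b\|_{\ell^2}$.

Write $\zeta=\bar\zeta+\zeta'$, where $\bar\zeta(x)=\ell^{-2}\sum_{y\in[0,\ell)^2}\zeta(x-y)$. In $\Sigma(b,\bar\zeta)$ we change $x$ to $x+y$ and then replace $b(x+y)$ by $b(x)$, at a cost $C\ell\|\na b\|_{\ell^2}$. The result is $\Sigma(b,\zeta)$ with $A_\ell q,A_\ell\chi$ in place of $q,\chi$. By (\ref{B3}) this is at most $C\ell^{-\kappa}\|b\|_{\ell^2}$.

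For the other part we have $\|\cN_{\zeta'}\|_{\ell^2}\le2$ and $\sum_x\|\zeta'(x)\|^2\le C\ell^2$. The Leibniz rule shows that $\xi=b\zeta'$ satisfies
\[
|\Sigma(b,\zeta')-\Sigma(1,\xi)|\le C\ell\|\na b\|_{\ell^2}, \qquad \sum_x\cN_\xi(x)\le C\|b\|_{\ell^2}+C\ell\|\na b\|_{\ell^2}.
\]
Now let $f=\sum_x\tau_{-x}\xi(x)$. Then $\pa f=\sum_x\tau_{-x}\na\xi(x)$, so $[f]\le\sum_x\cN_\xi(x)$. By translation invariance $\Sigma(1,\xi)=\langle q\cdot\pa f+D\chi\cdot Df\rangle$, and (\ref{C3}) completes the proof.
\end{proof}

We now turn to the measure $P$. Passing to a subsequence of the sequence which defines $P$, we may assume that $\ba_Q$ converges to a matrix $\ah$. The inequality (\ref{B2}) holds for $P$ when $h$ has finite support. The inequalities (\ref{D2}) pass to the limit for bounded continuous local functions, and extend by density. The property (\ref{C2}) holds for finite $S$, because integration over the variables in $S$ preserves bounded continuous local functions.

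Define $|\cdot|_*$ and $g$ by (\ref{E1}), so that $\La^{-1/2}|x|\le|x|_*\le|x|$. The homogenized Green's function on $\R^2$ is $G(x)=-g\log|x|_*$. Let $\sigma_{r,x}$ be the image of the uniform probability measure on the unit circle under $y\mapsto x+r\ah^{1/2}y$. Then
\be \label{D4}
G*\sigma_{r,x}(y) \ = \ -g\log\max[\,|y-x|_*,\,r\,].
\ee
We extend lattice functions to $\R^2$ by bilinear interpolation, and write $\phi(\nu)=\int\phi\,d\nu$. This is a random variable if $\nu$ has compact support and total mass zero. For $r\ge r_0=10^4$ and $x\in\Z^2$ we set
\[
m_r(x)=\phi(\sigma_{r,x}),
\]
\[
\F_r(x)=\F(\{|y-x|_*\le r+2\}), \qquad \F^r(x)=\F(\{|y-x|_*\ge r-2\}),
\]
omitting $x$ when $x=0$. The circle average $m_r(x)$ involves only sites which belong to both of these sets. We shall use the following three facts.
\begin{enumerate}
\item[(a)] If $f$ is $\F_r(x)$ measurable then so is $\langle f\,|\,\F^r(x)\rangle$.
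\item[(b)] For each $s>1$ there exists $N_s\ge2$ such that (\ref{D2}) holds for $\F_r(x)$ measurable $f$ and $\F^R(x)$ measurable $f'$ whenever $R\ge N_sr$.
\item[(c)] If $r\le R\le Nr$ and $|x-y|_*\le R$, then $\langle e^{t[m_r(x)-m_R(y)]}\rangle\le e^{Ct^2}$ for real $t$, where $C$ depends on $\La,N$.
\end{enumerate}
Here (a) follows from (\ref{C2}) and (b) from Proposition 2.1. For (c) we use the trace and Poincar\'e inequalities, which are scale invariant in two dimensions. They bound $|m_r(x)-m_R(y)|$ by $C$ times the $\ell^2$ norm of $\na\phi$ on a finite box, so (\ref{B2}) applies.

\begin{proposition}
There exists $\beta>0$ depending only on $\La$ with the following property. Suppose $r\ge r_0$ and $2r\le R\le Nr$, and set
\[
Y=m_r-m_R, \qquad u_0=G*(\sigma_{r,0}-\sigma_{R,0}).
\]
Let $\nu$ be a compactly supported complex measure with total mass zero and total variation $|\nu|$. Then for all $f\in L^3$ measurable with respect to $\F_r\vee\F^R$,
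\be \label{E4}
\big|\big\langle[Y-u_0(\nu)]\,fe^{\phi(\nu)}\big\rangle\big| \ \le \ Cr^{-\beta}(1+|\nu|)\,\|fe^{\phi(\nu)}\|,
\ee
where $u_0(\nu)=\int u_0\,d\nu$ and $C$ depends only on $\La,N$.
\end{proposition}
\begin{proof}
By density we may take $f$ to be a smooth function, bounded together with its derivatives, of finitely many of the differences which generate $\F_r$ and $\F^R$. We work on a large periodic cube $Q$.

Let $T=\log(R/r)$ and $\ve=r^{-1/4}$. Choose a smooth function $\psi(t)$ which equals $T$ for $t\le\ve$, equals $T-t$ on $[2\ve,T-2\ve]$, and vanishes for $t\ge T-\ve$, with $|\psi'|\le C$ and $|\psi''|\le C/\ve$. Set $u(x)=g\psi(\log[|x|_*/r])$. Writing $\grad$ for the continuum gradient, we have from (\ref{D4}) that
\[
|u-u_0|\le C\ve, \quad \|\grad(u-u_0)\|_{L^2(\R^2)}\le C\sqrt\ve, \quad |\grad u|\le\frac Cr, \quad |\grad^2u|\le\frac{C}{\ve r^2} \ .
\]
Integration by parts gives
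\be \label{F4}
Y \ = \ \int_{\R^2}\ah\grad u_0\cdot\grad\phi \ = \ \sum_xh(x)\cdot\na\phi(x).
\ee
Here $h_j(x)$ is the average of the $j$th component of $\ah\grad u_0$ against the translate by $x$ of a fixed bounded probability density supported in $[-1,1]^2$. Hence $\|h-\ah\na u\|_{\ell^2}\le C\sqrt\ve+C/(\ve r)$.

Let $w$ be as in Lemma 4.1, where $\ell$ is the largest power of $K$ not exceeding $r^{1/4}$, and let $\beta=\min[1/8,\kappa/4]$. We have $\|\na u\|_{\ell^2}\le C$ and $\|\na\na u\|_{\ell^2}\le C/(\ve r)$. It follows from (\ref{A2}), (\ref{B4}) and $\|\chi^j\|\le C\ell$ that
\be \label{G4}
\|Y-D^*w\|\le Cr^{-\beta}+C|\ba_Q-\ah|, \qquad \sup_y\|w(y)-u_0(y)\|\le Cr^{-\beta}.
\ee
The second bound holds also between lattice sites, since $u_0$ has Lipschitz constant at most $C/r$.

The field $w$ is exactly constant on $\{|x|_*\le r+2\}$ and on $\{|x|_*\ge R-2\}$, because $\na u$ vanishes there. The function $f$ is unchanged when a constant is added to $\phi$ on either of these sets. Hence $\sum_xw(x)D_xf=0$, and (\ref{A4}) gives
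\[
\langle fe^{\phi(\nu)}D^*w\rangle \ = \ \langle fe^{\phi(\nu)}w(\nu)\rangle.
\]
Now (\ref{E4}) follows from (\ref{G4}) and the Schwarz inequality on letting $L\ra\infty$. The uniform integrability needed for the limit is provided by (\ref{B2}).
\end{proof}

\section{Proof of Theorem 1.1}
In this section constants $C$ may depend also on $n,M$, but the exponents $\al,\beta$ depend only on $\La$. All the random variables we consider have finite moments of every order. We shall twice use the following remark. If $|\langle hf\rangle|\le\ve\|f\|_3$ for all $f$ measurable with respect to a $\sigma$ algebra $\mathcal G$, then
\be \label{A5}
\|\langle h\,|\,\mathcal G\rangle\|_p^p \ \le \ \ve\|h\|_{3(p-1)}^{p-1}, \qquad p\ge2.
\ee
To see this take $f=\bar k|k|^{p-2}$ with $k=\langle h\,|\,\mathcal G\rangle$.

For $|\mu|\le M$, $R\ge r\ge r_0$ and $\F_r$ measurable $f$, we define
\[
T_{r,R}f=(R/r)^{-g\mu^2/2}\big\langle fe^{\mu(m_r-m_R)}\,\big|\,\F^R\big\rangle, \qquad \Phi_R=R^{-g\mu^2/2}\big\langle e^{\mu[\phi(0)-m_R]}\,\big|\,\F^R\big\rangle.
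\]
By (a) these are $\F_R$ measurable. Successive conditioning shows that $T_{R,R'}T_{r,R}=T_{r,R'}$ and $T_{r,R}\Phi_r=\Phi_R$. Set $Z_R(\mu)=\langle\Phi_R\rangle$.

\begin{lem}
For every $p$ with $2\le p<\infty$ there exists $N(p)$, depending only on $p,\La$, such that
\be \label{B5}
\|T_{r,R}f\|_p \ \le \ C_p\|f\| \quad {\rm if \ }R\ge N(p)r.
\ee
Moreover there are an entire function $Z(\cdot)$ with $Z(0)=1$ and $\al\in(0,\beta/4)$ such that
\be \label{C5}
\|\Phi_R-Z(\mu)\| \ \le \ CR^{-\al}, \qquad R\ge r_0.
\ee
\end{lem}
\begin{proof}
Let $N=N_{3/2}$ be as in (b), and suppose first that $Nr\le R\le N^2r$. Set $Y=m_r-m_R$ and $h_t=(R/r)^{-gt^2\mu^2/2}e^{t\mu Y}$ for $0\le t\le1$. By (c) each moment of $h_t$ is bounded. We apply Proposition 4.1 with $\nu=t\mu(\sigma_{r,0}-\sigma_{R,0})$, for which $u_0(\nu)=t\mu g\log(R/r)$. It shows that
\[
\Big|\frac{d}{dt}\langle fh_t\rangle\Big| \ \le \ Cr^{-\beta}\|f\|_3
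\]
for $\F_r\vee\F^R$ measurable $f$. By (\ref{A5}) the function $k=\langle h_1-1\,|\,\F_r\vee\F^R\rangle$ satisfies $\|k\|_4\le Cr^{-\beta/4}$.

If $f$ is $\F_r$ measurable and $f'$ is $\F^R$ measurable, then (b) applied to $|f|^{4/3}$ and $|f'|^{4/3}$ gives $\|ff'\|_{4/3}\le\|f\|\,\|f'\|$. Therefore
\[
|\langle ff'(h_1-1)\rangle| \ = \ |\langle ff'k\rangle| \ \le \ Cr^{-\beta/4}\|f\|\,\|f'\|,
\]
which is the operator bound
\be \label{D5}
\big\|T_{r,R}f-\langle f\,|\,\F^R\rangle\big\| \ \le \ Cr^{-\beta/4}\|f\|, \qquad Nr\le R\le N^2r.
\ee

Any $R\ge Nr$ can be reached from $r$ by steps whose ratios lie in $[N,N^2]$. The product of the factors $1+Cr^{-\beta/4}$ over these steps is bounded, so (\ref{B5}) holds for $p=2$. For general $p$ let $s^2=p/(p-1)$. When $R=N_sr$, H\"older's inequality with (c) and (b) gives
\[
|\langle f'\,T_{r,R}f\rangle| \ \le \ C_p\|ff'\|_s \ \le \ C_p\|f\|_{s^2}\|f'\|_{s^2}.
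\]
Since $s^2\le2$, this step is bounded from $L^2$ to $L^p$. Using it as the last step we obtain (\ref{B5}) with $N(p)=NN_s$.

By (\ref{B2}) and (\ref{B5}) we have $\|\Phi_R\|\le C$ for all $R\ge r_0$. From (\ref{D5}) and the covariance inequality in (b) it follows that, for $Nr\le R\le N^2r$,
\[
|Z_R-Z_r|\le Cr^{-\beta/4}, \qquad \|\Phi_R-Z_R\|\le\tfrac12\|\Phi_r-Z_r\|+Cr^{-\beta/4}.
\]
The first inequality shows that the entire functions $Z_R(\cdot)$ converge locally uniformly, at the rate $R^{-\beta/4}$, to a limit $Z(\cdot)$. Iterating the second with $R=Nr$ gives (\ref{C5}) for any $\al<\min[\beta/4,\log2/\log N]$.
\end{proof}

Next we prove an upper bound of the correct order for several charges. For points $y_i\in\Z^2$ carrying charges $\mu_i$ with $\sum\mu_i=0$, we set
\[
W_r \ = \ \prod_{i<j}\big(1+|y_i-y_j|_*/r\big)^{-g\,{\rm Re}(\mu_i\mu_j)}.
\]
Fix $N'=4N(4n)$. Given at most $n$ points and $r\ge r_0$, there is a radius $R$ with $8r\le R\le Cr$ such that none of the distances $|y_i-y_j|_*$ lies in $(R/2,N'R)$. Indeed these intervals are disjoint for $R=8r(2N')^k$, $0\le k<n^2$. The relation $|y_i-y_j|_*\le R/2$ is then an equivalence relation. We call its classes the {\it clusters at scale $r$}.

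In each cluster $I$ we choose one of its points $y_I$, and give it the charge $\mu_I=\sum_{i\in I}\mu_i$. The points $y_I$ are at least $N'R$ apart. The weight $W_R$ of this new configuration is within a bounded factor of the weight $W_r$ of the old one.

\begin{lem}
Let $k\le n$ and $r\ge r_0$. Suppose $y_1,\dots,y_k$ satisfy $|y_i-y_j|_*\ge N'r$ for $i\ne j$, and that $\sum\mu_i=0$, $\sum|\mu_i|\le M$. If each $f_i$ is $\F_r(y_i)$ measurable, then
\be \label{E5}
\Big|\Big\langle e^{\sum_i\mu_im_r(y_i)}\prod_if_i\Big\rangle\Big| \ \le \ CW_r\prod_i\|f_i\|.
\ee
\end{lem}
\begin{proof}
We use induction on $k$. The case $k=1$ is trivial, since then $\mu_1=0$. For $k\ge2$ let $r'=\frac14\min|y_i-y_j|_*$, and write the integrand as
\[
e^{\sum_i\mu_im_{r'}(y_i)}\prod_i\Big(f_i\,e^{\mu_i[m_r(y_i)-m_{r'}(y_i)]}\Big).
\]
Everything here except the $i$th factor of the product is $\F^{r'}(y_i)$ measurable. By (a) this remains true when other factors have been replaced by their conditional expectations. Conditioning for each $i$ in turn, we find that the expectation equals
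\[
(r'/r)^{g\sum_i\mu_i^2/2}\,\Big\langle e^{\sum_i\mu_im_{r'}(y_i)}\prod_if_i'\Big\rangle,
\]
where $f_i'$ is obtained from $f_i$ by the operator $T_{r,r'}$ centered at $y_i$ with charge $\mu_i$. By (\ref{B5}) we have $\|f_i'\|_{4n}\le C\|f_i\|$. Since $\sum_i\mu_i^2/2=-\sum_{i<j}\mu_i\mu_j$, the prefactor has modulus at most $CW_r/W_{r'}$.

Now form the clusters at scale $r'$, with radius $R$. The two closest points lie in the same cluster, so there are fewer than $k$ clusters. The last integrand equals $e^{\sum_I\mu_Im_R(y_I)}\prod_If_I$, where
\[
f_I \ = \ \prod_{i\in I}f_i'\,e^{\mu_i[m_{r'}(y_i)-m_R(y_I)]}.
\]
The function $f_I$ is $\F_R(y_I)$ measurable, and $\|f_I\|\le C\prod_{i\in I}\|f_i'\|_{4n}$ by H\"older's inequality and (c). The induction hypothesis gives (\ref{E5}).
\end{proof}

We can now treat charges which are spread over circles, allowing the circles to overlap. Let $x_j,\mu_j$ be as in Theorem 1.1, and set
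\[
\nu_r=\sum_j\mu_j\sigma_{r,x_j}, \qquad \cI(\nu)=\frac12\iint G(x-y)\,d\nu(x)\,d\nu(y).
\]

\begin{lem}
For $r\ge r_0$ one has $\big|e^{-\cI(\nu_r)}\langle e^{\phi(\nu_r)}\rangle-1\big|\le Cr^{-\beta/2}$.
\end{lem}
\begin{proof}
Let $\Gamma(\nu)=e^{-\cI(\nu)}\langle e^{\phi(\nu)}\rangle$. We first check that $\Gamma(\nu_r)\ra1$ as $r\ra\infty$ with the points fixed. By (\ref{D4}) the integral of $G(x-y)$ against $\sigma_{r,x_j}\otimes\sigma_{r,x_k}$ is $-g\log r+O(|x_j-x_k|/r)$, so $\cI(\nu_r)\ra0$. Also $m_r(x+e_i)-m_r(x)$ is an average of values of $\na_i\phi$ with weights at most $C/r$. Hence $\langle e^{\phi(\nu_r)}\rangle\ra1$ by (\ref{B2}). Summing over dyadic radii, we see that it suffices to prove
\be \label{F5}
|\Gamma(\nu_{2r})-\Gamma(\nu_r)| \ \le \ Cr^{-\beta/2}.
\ee

For $0\le t\le1$ let $\sigma_j^t=(1-t)\sigma_{r,x_j}+t\sigma_{2r,x_j}$ and $\nu^t=\sum_j\mu_j\sigma_j^t$. With $Y_j=m_r(x_j)-m_{2r}(x_j)$ and $u_j=G*(\sigma_{r,x_j}-\sigma_{2r,x_j})$ we have
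\be \label{G5}
\frac{d}{dt}\Gamma(\nu^t) \ = \ -e^{-\cI(\nu^t)}\sum_j\mu_j\big\langle[Y_j-u_j(\nu^t)]\,e^{\phi(\nu^t)}\big\rangle.
\ee
By (\ref{D4}) the integral of $G(x-y)$ against $\sigma_j^t\otimes\sigma_k^t$ is $-g\log(r+|x_j-x_k|_*)+O(1)$, also when $j=k$. Since $\sum\mu_j=0$, it follows that $|e^{-\cI(\nu^t)}|\le C/W_r$.

Form the clusters at scale $r$, with radius $R$. For each cluster $I$ set
\[
\nu_I=\sum_{k\in I}\mu_k(\sigma_k^t-\sigma_{R,y_I}), \quad {\rm so \ that} \quad e^{\phi(\nu^t)}=e^{\sum_I\mu_Im_R(y_I)}\prod_Ie^{\phi(\nu_I)}.
\]
Each $e^{\phi(\nu_I)}$ is $\F_R(y_I)$ measurable, and its moments are bounded by (c).

Fix $j$, and let $I$ be the cluster containing it. The function $u_j$ vanishes where $|y-x_j|_*\ge2r$, so $u_j(\nu^t)=u_j(\nu_I)$. Set $h=[Y_j-u_j(\nu_I)]e^{\phi(\nu_I)}$. Since $\F^R(y_I)\subset\F^{2r}(x_j)$, Proposition 4.1 centered at $x_j$ and (\ref{A5}) give
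\[
\|\langle h\,|\,\F^R(y_I)\rangle\| \ \le \ Cr^{-\beta/2}.
\]
In the $j$th expectation of (\ref{G5}) all factors other than $h$ are $\F^R(y_I)$ measurable, so we may replace $h$ by this conditional expectation. By (a) and Lemma 5.2 the $j$th expectation is then at most $Cr^{-\beta/2}W_r$ in modulus. This proves (\ref{F5}).
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Let $r=\min|x_j-x_k|_*/N'$, and suppose first that $r\ge r_0$. Let $\Phi^{(j)}$ be the function $\Phi_r$ centered at $x_j$ with charge $\mu_j$. Conditioning as in Lemma 5.2, we have
\be \label{H5}
\big\langle e^{\sum_j\mu_j\phi(x_j)}\big\rangle \ = \ r^{g\sum_j\mu_j^2/2}\,\Big\langle e^{\phi(\nu_r)}\prod_j\Phi^{(j)}\Big\rangle.
\ee
We replace the factors $\Phi^{(j)}$ by $Z(\mu_j)$ one at a time. By (\ref{C5}) and (\ref{E5}) this changes the last expectation by at most $Cr^{-\al}W_r$, and $W_r\le C|e^{\cI(\nu_r)}|$. Lemma 5.3 then shows that (\ref{H5}) equals
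\[
r^{g\sum_j\mu_j^2/2}\,e^{\cI(\nu_r)}\Big[\prod_jZ(\mu_j)+O(r^{-\al})\Big].
\]
The circles bound disjoint regions, so by (\ref{D4}) the factor in front of the bracket is exactly $\prod_{j<k}|x_j-x_k|_*^{-g\mu_j\mu_k}$. This is (\ref{F1}).

If $r<r_0$ we only need to bound the left side of (\ref{F1}) by a constant. We form the clusters at scale $r_0$, whose radius $R$ is bounded, and apply Lemma 5.2 with $f_I=\exp\sum_{j\in I}\mu_j[\phi(x_j)-m_R(y_I)]$. By (\ref{B2}) we have $\|f_I\|\le C$. The expectation in (\ref{F1}) is therefore at most $CW_{r_0}\le C\prod_{j<k}|x_j-x_k|_*^{-g\,{\rm Re}(\mu_j\mu_k)}$ in modulus, as required.
\end{proof}

\section{Proof of Theorem 1.2}
We combine the algebraic rate in (\ref{C5}) with an approximate logarithmic convexity. Let $X=\phi(0)-m_R$, so that $Z_R(\mu)=R^{-g\mu^2/2}\langle e^{\mu X}\rangle$. Take $\theta=1$ for the first assertion of the theorem and $\theta=i$ for the second. We claim that for real $t,\ve$,
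\be \label{A6}
Z_R(\theta t)\ge0, \qquad Z_R(\theta[t+\ve])^2\le R^{C_0\ve^2}\,Z_R(\theta t)\,Z_R(\theta[t+2\ve]),
\ee
where $C_0$ does not depend on $R,t,\ve$. For $\theta=1$ this follows from the Schwarz inequality, with $C_0=g$.

Suppose $\theta=i$ and $V$ is given by (\ref{C1}) with $z\ge0$. Then $P_Q$ has a density with respect to the Gaussian measure defined by the quadratic part of $V$. Expanding the exponential of the cosines, we write this density as $\sum_kc_ke^{i\Xi_k(\phi)}$, where the $\Xi_k$ are real linear functions and the $c_k\ge0$ are summable. Let $v_k$ be the Gaussian variance of $\Xi_k$, let $v$ be that of $X$, and let $b_k$ be their Gaussian covariance. With respect to $P_Q$ we then have
\[
F(t) \ = \ \langle e^{itX}\rangle \ = \ e^{-vt^2/2}\sum_kc_k\,e^{-v_k/2-tb_k}.
\]
Hence $F>0$, and the Schwarz inequality gives $F(t+\ve)^2\le e^{v\ve^2}F(t)F(t+2\ve)$. The identity (\ref{F4}) is valid for any $R>r$, and with $r=r_0$ it shows that $v\le C_0\log R$ uniformly in $L$. We let $L\ra\infty$. Since the factor $R^{gt^2/2}$ is logarithmically convex in $t$, we obtain (\ref{A6}).

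By (\ref{C5}) we have $|Z_R-Z|\le CR^{-\al}$ on bounded sets, so $Z(\theta t)\ge0$. Suppose $Z(\theta t)=0$ for some real $t$. Then (\ref{A6}) implies
\[
Z_R(\theta[t+\ve])^2 \ \le \ CR^{C_0\ve^2-\al}.
\]
Letting $R\ra\infty$, we see that $Z(\theta[t+\ve])=0$ whenever $C_0\ve^2<\al$. This is impossible, since $Z(\cdot)$ is entire and $Z(0)=1$.

Finally, for the potential (\ref{C1}) with either sign of $z$, the measure $P$ is invariant under the symmetries of $\Z^2$. By (\ref{H1}) the norm $|\cdot|_*$ is also invariant, and so it is a multiple of the Euclidean norm. Thus (\ref{G1}) is the case $n=2$ of (\ref{F1}), with $A(\rho)$ a positive multiple of $Z(i\rho)Z(-i\rho)=|Z(i\rho)|^2$. \qed

\end{document}
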